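\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\h}{\mathsf h}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{var}}

\begin{document}
\title{Optimal Variational Estimates for the Bilinear Hilbert Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A symmetric variation norm of the truncated bilinear Hilbert transform is shown
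to be bounded from $L^r\times L^s$ to $L^p$ exactly when it is almost surely
finite on Brownian paths. This holds for all $1<r,s\le\infty$ with
$1/p=1/r+1/s>0$. In particular, the norm of the $q$-variation operator grows
like $(\log\frac1{q-2})^{1/2}$ as $q\downarrow2$.
\end{abstract}
\maketitle

\section{Introduction}

For $q>2$, the $q$-variation of a martingale is controlled by its final value.
This is L\'epingle's inequality \cite{Le}, which Bourgain \cite{Bo} brought into
ergodic theory. Its analogues for linear averages and singular integrals can be
found in \cite{CJRW,JKRW,JSW}. The inequality fails at $q=2$, and Taylor
\cite{Ta} located the exact threshold for Brownian motion.

We determine the corresponding threshold for the truncations
\[
H_\varepsilon(f,g)(x)=\int_{|t|>\varepsilon}f(x-t)g(x+t)\,\frac{dt}t
\]
of the bilinear Hilbert transform, for all exponents
\begin{equation}\label{range}
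1<r,s\le\infty,\qquad \frac1p=\frac1r+\frac1s>0 .
\end{equation}
For $p>2/3$, the transform was bounded by Lacey and Thiele \cite{LT} and its
maximal truncation by Lacey \cite{La}. In that range Do, Oberlin and Palsson
\cite{DOP} estimated the variation of smooth truncations, and Becker and Durcik
\cite{BD} the long and short variations of bilinear averages. Zeng and Fan
\cite{ZF} then bounded the $q$-variation of $H_\varepsilon$ for $q>2$,
$1<r,s<\infty$ and $p>2/3$. The condition $p>2/3$ has since been removed for the
transform itself by Alves and Grafakos \cite{AG1,AG2} and by Cao, Yang, Yuan and
Zhao \cite{CYYZ}, and for the bilinear maximal function in \cite{BM}. The range
\eqref{range} cannot be enlarged \cite{AG2}. For the triangular Hilbert
transform, the $q$-variation with $q>2$ is bounded on $L^3\times L^3$ \cite{OA};
see also \cite{TH}.

All functions below are real valued. Let $\Psi$ be a \emph{symmetric norm} on
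finitely supported sequences, that is, a norm invariant under permutations and
changes of sign. For a path $a$ put
\[
V_\Psi(a)=\sup_{\varepsilon_0<\dots<\varepsilon_n}
\Psi\bigl((a(\varepsilon_{k+1})-a(\varepsilon_k))_{k<n}\bigr).
\]
The choice $\Psi=\ell^q$ gives the $q$-variation $V_q$. Let $W$ denote Brownian
motion on $[0,1]$.

\begin{thm}\label{main}
Assume \eqref{range} and let $\Psi$ be a symmetric norm. The inequality
\begin{equation}\label{VPsi}
\bigl\|V_\Psi(H_\varepsilon(f,g):\varepsilon>0)\bigr\|_{L^p(\R)}
\le C\|f\|_{L^r(\R)}\|g\|_{L^s(\R)}
\end{equation}
holds with a finite constant if and only if $V_\Psi(W)<\infty$ almost surely.
\end{thm}

Sufficiency comes from a more general statement. Let $\cN$ be a supremum of
countably many functionals $a\mapsto|\sum_{i\le n}\mu_ia(\varepsilon_i)|$. On
continuous paths every $V_\Psi$ has this form. We call $\cN$ a \emph{martingale
seminorm} if
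\begin{enumerate}[(a)]
\item $\cN(a)\le CV_2(a)$ for every path $a$;
\item for $1<p_0<\infty$, every martingale $0=M_0,M_1,\dots,M_n$ and all
$\varepsilon_1>\dots>\varepsilon_n>0$, the path
$a(\varepsilon)=\sum_{\varepsilon_j>\varepsilon}(M_j-M_{j-1})$ satisfies
$\|\cN(a)\|_{p_0}\le C_{p_0}\|M_n\|_{p_0}$.
\end{enumerate}
Our bounds depend on $\cN$ only through these constants. We write $\av f_J$ for
the mean of $f$ on $J$, and $\av f_{r,J}=\av{|f|^r}_J^{1/r}$.

\begin{thm}\label{general}
Let $\cN$ be a martingale seminorm. Under \eqref{range},
\[
\|\cN(H_\varepsilon(f,g):\varepsilon>0)\|_p\lesssim\|f\|_r\|g\|_s .
\]
Moreover, if $1<r_1,r_2,r_3<\infty$ and $\sum1/r_i<2$, then
\begin{equation}\label{sparse}
\int_\R\cN(H_\varepsilon(f,g):\varepsilon>0)\,|h|\lesssim
\int_\R\sup_{J\ni x}\av f_{r_1,J}\av g_{r_2,J}\av h_{r_3,J}\,dx ,
\end{equation}
where $J$ runs over bounded intervals.
\end{thm}

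Inequality \eqref{sparse} is a sparse bound of the kind studied in \cite{CDO}.

\begin{cor}\label{cor}
Assume \eqref{range}.
\begin{enumerate}[\rm(i)]
\item \eqref{VPsi} holds for the Orlicz norm of Taylor's function
$\psi(t)=t^2/\log\log(e^e+1/t)$.
\item For $\Psi=\ell^q$, $q>2$, the best constant in \eqref{VPsi} is comparable to
$\bigl(\log(e+\frac1{q-2})\bigr)^{1/2}$, up to factors depending only on $r,s$.
\item \eqref{VPsi} holds for $\Psi=\ell^{2,\infty}$. This is the jump inequality
with the supremum over the jump size inside the $L^p$ norm.
\item Uniformly over increasing sequences $(t_i)$,
\[
\Bigl\|\Bigl(\sum_i\sup_{t_i\le\varepsilon\le t_{i+1}}
|H_\varepsilon(f,g)-H_{t_i}(f,g)|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\|f\|_r\|g\|_s .
\]
\end{enumerate}
\end{cor}

In the local $L^2$ range the proof also covers the triangular Hilbert transform
$\mathcal T_\varepsilon(F,G)(x,z)=\int_{|t|>\varepsilon}F(x,z+t)G(x+t,z)\,dt/t$.

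\begin{thm}\label{tri}
Let $\cN$ be a martingale seminorm, $2<r,s<\infty$ and $1/p=1/r+1/s>1/2$. Then
$\cN(\mathcal T_\varepsilon:\varepsilon>0)$ is bounded from
$L^r(\R^2)\times L^s(\R^2)$ to $L^p(\R^2)$. The same bound holds on $\R$ for
$\int_{|t|>\varepsilon}f(x+\alpha t)g(x+\beta t)\,dt/t$, uniformly in
$(\alpha,\beta)\ne(0,0)$.
\end{thm}

We do not prove uniformity in the slopes outside this range.

As in \cite{ZF}, we split $H_\varepsilon$ into a smooth truncation and an error
term. The error term has bounded $2$-variation. The smooth truncation is an
average of dyadic models, in the manner of Petermichl \cite{Pe}. The main point is
that each model is a sum of martingales, for enlarged filtrations, and of a path
of bounded $2$-variation.

Several ingredients are adapted from earlier work. The passage to the triangular
form is as in \cite{KTZ}, and the use of traces and of a spectral function as an
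energy follows \cite{OA}. Section~3 follows the scheme of \cite{AG1}: dense parts
are removed with increasing thresholds, the residual functions are expanded in a
fixed family, and the removed parts are treated by an averaging identity. We test
density on rectangles, as in \cite{KLM}. The control of an enlargement of
filtration by entropy goes back to \cite{Yo}. No bound for a bilinear singular
integral is assumed.

Section~2 introduces the model, and Section~3 estimates it on sets of small
density. Section~4 contains the martingale decomposition. Theorems~\ref{general}
and~\ref{tri} are proved in Section~5, and Theorem~\ref{main} and
Corollary~\ref{cor} in Section~6.

\section{Estimates for the dyadic model}

Here we prove the $L^2$ estimates on which the rest of the paper depends. Identify
$\R^2$ with the plane $\Pi=\{(x,y,z):y=x+z\}$. Any two of $x,y,z$ are coordinates
on $\Pi$, and all three pairs define the same area. Given three functions on
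$\Pi$, we express them as $F_1(x,y)$, $F_2(y,z)$, $F_3(z,x)$. Then
\begin{equation}\label{phi}
\mathcal T_\varepsilon(F_1,F_2)(x,z)=\int_{|t|>\varepsilon}\varphi(t)\frac{dt}t,
\quad \varphi(t)=F_1(x,x+z+t)F_2(x+z+t,z).
\end{equation}
On $\Pi$ put $X=x-z=2x-y=y-2z$. If $F_1=f(X)$ and $F_2=g(X)$, then \eqref{phi}
equals $H_\varepsilon(f,g)(X)$.

A \emph{cell} is a dyadic square $Q$ in the coordinates $(x,z)$. Let $2\ell_Q$ be
its side, $I_x\times I_z$ its upper right quarter, and $I_y$ the left half of
$I_x+I_z$. The sets $I_x\times I_y$, $I_y\times I_z$, $I_z\times I_x$, viewed in
$\Pi$, are the \emph{boxes} of $Q$. All three lie in $Q$.

Throughout, $\cB$ is a finite family of cells inside a cell $Q_0$, and we rescale
so that $|Q_0|=1$. In Sections~2 and~3 we fix $m\ge1$ and assume that the ratios
of the sides in $\cB$ are powers of $2^m$. For each $Q\in\cB$ and $v\in\{x,y,z\}$
let $N_v$ be a function on $I_v$ with mean zero and $|N_v|\le1$, constant on
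dyadic intervals of length $2^{-m}\ell_Q$. Constants will not depend on $m$ or on
the $N_v$. Define
\[
K_Q(x,z)=1_{I_x}(x)1_{I_z}(z)\av{F_1(x,\cdot)N_yF_2(\cdot,z)}_{I_y},
\qquad B_Q=N_xK_QN_z .
\]

\begin{prop}\label{L2}
If $\av{F_1^2}_Q\le a$ and $\av{F_2^2}_Q\le b$ for all $Q\in\cB$, then for every
$E\subset Q_0$ and all signs
\[
\sum_{Q\in\cB}\|K_Q\|_2^2\lesssim ab,\qquad
\int_E\Bigl|\sum_{Q\in\cB}\pm B_Q\Bigr|\lesssim(ab|E|)^{1/2}.
\]
\end{prop}

We shall need more flexible versions of these bounds. At a cell $Q$, let $T_i$ be
the operator with kernel $F_i$ between the spaces $L^2(I_v)$, taken with
normalized measure. Then
\[
\int B_QF_3=\ell_Q^2\tr(N_xT_1N_yT_2N_zT_3).
\]
We use $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\mathcal S_k}$ for the
Schatten norms. For operators depending on $Q$ we put
$[A]^2=\sum_{Q\in\cB}\ell_Q^2\|A_Q\|_{\mathcal S_2}^2$.

A \emph{system} in the variable $v$ is a finite list of square integrable
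functions $u(v)$, each attached to a cell $Q_u\in\cB$. Its \emph{size} is
$\sum_u|Q_u|$, and $u$ is \emph{active} at $Q$ if $Q_u\supset Q$. Give each $u$
its own vector $e_u$ from an orthonormal basis of $\ell^2$, and set
$\tilde u=u\oplus e_u$. We work in $L^2(I_v;\R\oplus\ell^2)$, where the $T_i$ act
on the first coordinate and $N_v$ multiplies all coordinates. Let $U_Q$ be the
span of the active $\tilde u$, and $P$ the orthogonal projection onto it. The Gram
matrix of the $\tilde u$ on any interval is at least the identity.

\begin{lem}\label{det}
If a system has size at most $d$ and $\av{u^2}_{Q_u}\le L$ for all $u$, then
$[PN_vP]^2\lesssim d\log(1+L)$.
\end{lem}

\begin{proof}
Use the coordinates $(x,y)$ if $v\ne z$, and $(y,z)$ otherwise. Consider the
dyadic squares $R$ in these coordinates whose sides lie in the progression of
ratio $2^m$ containing the $\ell_Q$. Let $\Gamma_R$ be the Gram matrix, on the
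$v$-side of $R$, of those $\tilde u$ with $R\subset Q_u$. If $R$ is the box of
$Q$, these are exactly the functions active at $Q$.

Let $R'$ be a random subsquare of $R$ of the next size. Let $\Gamma'$ be the Gram
matrix of the same functions on $R'$, and put
$Y=(\Gamma_R^{-1/2}\Gamma'\Gamma_R^{-1/2})^{1/2}$. Since $\E Y^2=1$ and
$t^2-1-\log t^2\ge(t-1)^2$,
\[
\log\det\Gamma_R-\E\log\det\Gamma'\ge\E\|Y-1\|_{\mathcal S_2}^2 .
\]
If $R$ is the box of $Q$, the matrix of $PN_vP$ is $\E[N_v(Y-1)(Y+1)]$. As
$\E(Y+1)^2\le4$, the Cauchy--Schwarz inequality gives
$\|PN_vP\|_{\mathcal S_2}^2\le4\E\|Y-1\|_{\mathcal S_2}^2$.

In passing from $\Gamma'$ to $\Gamma_{R'}$, each added function raises $\log\det$
by at most $\log(1+\av{u^2}_{R'})$. A given $u$ is added on disjoint squares in
$Q_u$. By Jensen's inequality its total cost, weighted by area, is at most
$|Q_u|\log(1+L)$. Finally, $\sum|R|\log\det\Gamma_R$, taken over one generation,
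is nonnegative and vanishes for large squares. Telescoping proves the lemma.
\end{proof}

An \emph{input} is a family $(F_Q)_{Q\in\cB}$ placed in one of the three
positions, $F_Q$ being the kernel of $T$ at the cell $Q$. Take a system in a
variable $v$ of the input. Subspaces $W_Q\subset U_Q+N_vU_Q$ are called \emph{new}
if $W_Q\perp\tilde u$ whenever $Q_u\supsetneq Q$. Let $\cE>0$ be nondecreasing on
$[1,\infty)$, with $\cE(d)/d$ decreasing to $0$. The input has \emph{profile}
$\cE$ if $\|T\|^2\le\cE(1)$ at every cell and
\[
[TP_W]^2\le\cE(d)
\]
for all systems of size at most $d$ and all new subspaces. Here $P_W$ projects
onto $W_Q$, and we require the same for $T^*$ and the other variable.

If $Q\subsetneq Q'$ and their boxes meet, then $N_v(Q')$ is constant on $I_v(Q)$.
Hence $W_{Q'}$, restricted to $I_v(Q)$, is orthogonal to $W_Q$. It follows that
\begin{equation}\label{orth}
\text{the spaces $L^2\otimes W_Q$, each placed on its box, are orthogonal in
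$L^2(\Pi)$.}
\end{equation}
For a fixed function $F$, Bessel's inequality therefore gives
$[TP_W]^2\le\int_{Q_0}F^2$. In particular, a function bounded by $1$ has
profile~$1$.

\begin{lem}\label{select}
Let an input have profile $\cE$, and let $k\ge0$. In each of its two variables
there is a system of integer valued functions, of size at most $2^k$ and with
$\av{u^2}_{Q_u}\lesssim2^k$, such that the projections $P',P$ satisfy
\[
\|T^{(k)}\|^2\lesssim2^{-k}\cE(2^k),\qquad T^{(k)}:=T-P'TP,
\]
at every cell. The systems do not depend on the $N_v$. For a fixed function
bounded by $1$, with $\cE=1$, we also have $|u|\lesssim2^{k/2}$ and
$\|\sum_u1_{Q_u}\|_n\lesssim_n2^k$ for all $n<\infty$.
\end{lem}

\begin{proof}
Put $\sigma^2=40\cdot2^{-k}\cE(2^k)$, and go through the cells from large to
small. As long as $\|T(1-P)\|>\sigma$ at $Q$, choose a unit vector $\omega$ such
that $\varrho=(1-P)T^*\omega$ has norm greater than $\sigma$. Attach to $Q$ the
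function $u=\lfloor4\sigma^{-1}T^*\omega\rfloor1_{I_v}$. The vector
$w=(1-P)\tilde u$ is within $\sqrt2$ of $4\varrho/\sigma$, so
\[
\|Tw\|\ge\av{w,\varrho}\ge\frac{4-\sqrt2}{4+\sqrt2}\,\sigma\|w\|
\ge\frac\sigma3\|w\|.
\]
The vectors $w$ obtained at $Q$ are orthogonal and span a new subspace. If the
size reached a value $d>2^k$, we would have
$d\sigma^2/36\le\cE(d)\le d2^{-k}\cE(2^k)$, which is false. Thus the process
stops. Treat $T^*$ in the same way. Then $\|T^{(k)}\|\le2\sigma$, and the bound on
$\av{u^2}_{Q_u}$ follows from $\|T\|^2\le\cE(1)$.

For a fixed bounded function we have $|T^*\omega|\le1$. Applying \eqref{orth}
inside an arbitrary cell $Q$ gives $\sum_{Q_u\subset Q}|Q_u|\lesssim2^k|Q|$, and
this Carleson condition implies the moment bounds.
\end{proof}

Put $T^{(-1)}=T$.

\begin{lem}\label{trace}
Let three inputs have profiles $\cE_i$, and write $e_{i,k}=\cE_i(2^k)^{1/2}$. For
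$k_0\ge-1$,
\begin{gather}
[T_1^{(k_0)}N_yT_2^{(k_0)}]\lesssim\sum_{k>k_0}(k+1)2^{-k/2}e_{1,k}e_{2,k},
\label{two}\\
\sum_Q\ell_Q^2\bigl|\tr(N_xT_1^{(k_0)}N_yT_2^{(k_0)}N_zT_3^{(k_0)})\bigr|
\lesssim\sum_{k>k_0}(k+1)2^{-k/2}e_{1,k}e_{2,k}e_{3,k}.\label{three}
\end{gather}
If $k_0\ge0$, replacing $T_3^{(k_0)}$ by $T_3$ changes the left side of
\eqref{three} by $O\bigl((k_0+1)e_{1,k_0}e_{2,k_0}\sup_Q\|T_3\|\bigr)$.
\end{lem}

\begin{proof}
Fix $k\ge0$. Let $P_v$ be the projection for the union of all systems in the
variable $v$ given by Lemma~\ref{select} at levels at most $k$. This union has
size $O(2^k)$. For $k'\in\{k-1,k\}$,
\[
P_yN_yT_2^{(k')}=(P_yN_yP_y)T_2^{(k')}+P_yN_y(1-P_y)T_2 .
\]
Estimate the first term by Lemmas~\ref{det} and~\ref{select}. For the second, use
the profile with the new subspaces $(1-P_y)N_yU_Q$. We obtain
\begin{equation}\label{one}
[P_yN_yT_2^{(k')}]\lesssim(k+1)^{1/2}e_{2,k},
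\end{equation}
and likewise for each input and each of its variables.

The difference $A=T_1^{(k-1)}-T_1^{(k)}$ satisfies $A=P_xAP_y$ and
$\|A\|\lesssim2^{-k/2}e_{1,k}$. Hence
\[
|\tr(N_xAN_yT_2^{(k')}N_zT_3^{(k'')})|\le
\|A\|\,\|P_yN_yT_2^{(k')}\|_{\mathcal S_2}\|T_3^{(k'')}N_xP_x\|_{\mathcal S_2}.
\]
Raise the indices from $k-1$ to $k$ one at a time, use \eqref{one}, and sum over
$k>k_0$. Since $\|T_i^{(k)}\|\to0$ and
$\|T_i^{(k)}\|_{\mathcal S_2}\le2\|T_i\|_{\mathcal S_2}$, this proves
\eqref{three}. The same telescoping with two factors gives \eqref{two}. The last
assertion follows from \eqref{one} too, because $A=T_3-T_3^{(k_0)}$ satisfies
$A=P_zAP_x$ and $\|A\|\le\|T_3\|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{L2}]
On each maximal cell of $\cB$, the functions $F_1,F_2$ have the constant profiles
$4a,4b$. So \eqref{two} gives the first bound. For the second, let $|F_3|\le1_E$,
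and sort the cells by the dyadic number $c$ with $c/2<\av{1_E}_Q\le c$. The
maximal cells of one class have total area at most $\min(1,2|E|/c)$. By
\eqref{three}, the class contributes $O((abc)^{1/2})$ times this area. Now sum
over $c$.
\end{proof}

The next lemma describes the part removed in Lemma~\ref{select}. Let $\h_I$ be $1$
on the left half of $I$, $-1$ on the right half, and $0$ elsewhere. Take
\begin{equation}\label{signs}
N_x=\h_{I_x},\qquad N_z=\h_{I_z},\qquad
N_y=\sum_{I\subset I_y,\ |I|=2^{1-m}\ell_Q}\pm\h_I,
\end{equation}
with $I$ dyadic and independent random signs for all pairs $(Q,I)$. When $m=1$ the
signs play no role in the following bounds.

\begin{lem}\label{structure}
Let $|F_1|,|F_2|\le1$ and $k\ge0$. Let $K_Q^{(k)}$ be the kernel of the
compression of $T_1^{(k)}N_yT_2^{(k)}$ to the first coordinates. Then
$\sum_Q\|K_Q^{(k)}\|_2^2\lesssim2^{-2k/3}$, and $K_Q-K_Q^{(k)}=K'_Q+K''_Q$ on
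$I_x\times I_z$. Here $K'_Q$ depends on $z$ only through the active functions
$u(z)$, and $K''_Q$ depends on $x$ only through the active functions $u(x)$.
Moreover, $|K'_Q|\le w'_Q(x)$ and $|K''_Q|\le w''_Q(z)$, where
\[
\E_\pm\sum_Q\int_{I_x\times I_z}(w_Q')^2+(w_Q'')^2\lesssim2^{Ck-m}.
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{two}. As the Gram matrices are at least the
identity, $T_i-T_i^{(k)}$ is a combination of the active $\tilde u\otimes\tilde u'$
with coefficients bounded by $1$. Thus $K_Q-K_Q^{(k)}$ is such a combination of the
functions
\[
\av{F_1(x,\cdot)uN_y}_{I_y}u'(z),\quad
u'(x)\av{uF_2(\cdot,z)N_y}_{I_y},\quad
u''(x)\av{uu'N_y}_{I_y}u'''(z).
\]
Put the first kind in $K'_Q$ and the others in $K''_Q$. If $d_Q$ functions are
active, we may take
$(w'_Q)^2=C(2^kd_Q)^4\sum_u\av{F_1(x,\cdot)uN_y}_{I_y}^2$. Expand $d_Q^4\sum_u$ as
a sum over five functions, and let $Q^*$ be the intersection of their cells.
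Bessel's inequality for the Haar system gives
\[
\E_\pm\sum_{Q\subset Q^*}\int_{I_x\times I_z}\av{F_1(x,\cdot)uN_y}_{I_y}^2
\le2^{1-m}\int_{Q^*}F_1^2u^2\lesssim2^{k-m}|Q^*|.
\]
The sum of the $|Q^*|$ is $\int(\sum_u1_{Q_u})^5\lesssim2^{5k}$. The other two
kinds are handled in the same way.
\end{proof}

\section{Estimates for inputs of small density}

This section uses the special form of the inputs of the bilinear Hilbert
transform. It is the step that reaches all $p>1/2$.

\begin{prop}\label{small}
Suppose that two of $|F_1|,|F_2|,|F_3|$ are bounded by $1_A(X)$ and $1_B(X)$, and
the third by $1$. Let $A\subset X(Q_0)$, and assume $\av{1_B}_{X(Q)}\le b\le1$ for
$Q\in\cB$. Then, for every $\delta\in(0,1)$,
\[
\sum_{Q\in\cB}\Bigl|\int B_QF_3\Bigr|\lesssim_\delta(|A|b)^{1-\delta}.
\]
\end{prop}

We write the proof for $|F_1|\le1_A(X)$ and $|F_2|\le1_B(X)$. It uses only that
$X$ has two nonzero coefficients in each pair of coordinates, so the statements
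below hold in every position. For arbitrary inputs and $\cB'\subset\cB$ put
\[
\Phi_{\cB'}=\sum_{Q\in\cB'}\ell_Q^2|\tr(N_xT_1N_yT_2N_zT_3)|.
\]
For $V\lesssim1$, the notation $U\lessapprox_\rho V$ means that for every
$\delta\in(0,1)$ there are $C,c>0$, depending only on $\delta$, with
$U\le C(V^{1-\delta}+\rho^c)$.

A family is \emph{rooted} if one of its cells, the top $Q_1$, contains all the
others. A set $S$ of values of $x$ has \emph{density at most} $\xi$ on a family if
$\av{1_S}_{x(Q)}\le\xi$ for all its cells, and similarly for $y,z$. Let
$0<\alpha,\rho\le1$. A set $A\subset\R$ is $(\alpha,\rho)$-\emph{spread at scale}
$\ell$ if
\begin{equation}\label{spread}
|\{(x,y)\in S\times S':2x-y\in A\}|\le\alpha|S||S'|+\rho\ell^2
\end{equation}
whenever $S\times S'$ lies in a dyadic square of side $\ell$. An input on a rooted
family is $(\alpha,\rho)$-\emph{regular with support} $S\times S'$ if
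\[
F_Q=F\,1_{A_{\ell_Q}}(X),\qquad |F|\le1_S(x)1_{S'}(y),
\]
where $A_\ell$ increases with $\ell$ and is $(\alpha,\rho)$-spread at scale $\ell$
for all dyadic $\ell\le\ell_{Q_1}$.

\begin{lem}\label{regular}
If $S,S'$ have densities at most $\xi,\upsilon$, such an input has a profile
$C\min(\kappa^2d^{1/2},d^{1/4})$, relative to $Q_1$, with
$\kappa\lessapprox_\rho\alpha(\xi\upsilon)^{1/2}$.
\end{lem}

\begin{proof}
Let $|Q_1|=1$, and put $A_\ell=\emptyset$ below the smallest scale of the family.
In this proof squares are dyadic in $(x,y)$ and have side at most $1/2$.

Suppose $|G|\le1_{A_\ell}(X)$ on a square $L$ of side $\ell$ or $\ell/2$, with
normalized measure. Inequality \eqref{spread} extends from indicators to functions
with values in $[0,1]$. Apply it to the variables $(x',y')$ in
$\int|G(x,y)G(x',y)G(x,y')G(x',y')|$, and then to $(x,y)$. The operator $T_G$ on
$L$ thus satisfies
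\begin{equation}\label{S4}
\|T_G\|_{\mathcal S_4}^2\lesssim\alpha\av{|G|}_L+\rho^{1/2}.
\end{equation}
Also, by \eqref{spread}, each cell $Q$ of the family satisfies
\begin{equation}\label{mass}
\int_Q|F_Q|\lesssim(\alpha\xi\upsilon+\rho)|Q|.
\end{equation}
These two bounds give the required estimate of $\|T\|$.

We next express the $F_Q$ through fixed functions. For a square $R$ of side
$\ell\le1/4$ put
\[
\mu(R)=\ell^{-1}|(A_{2\ell}\setminus A_\ell)\cap X(R)|,\qquad
\nu(R)=\sum_{R'\supset R}\mu(R'),
\]
with $\mu=\nu=0$ for side $1/2$. The sets $A_{2\ell}\setminus A_\ell$ are
disjoint, so $\sum_{R'\subset R}\mu(R')|R'|\lesssim|R|$. Hence
$\nu^*=\sup_R\nu(R)1_R$ has norm $O(1)$ in $L^2(Q_1)$. At a point with
$X\in A_{2\ell}\setminus A_\ell$ let $\bar\nu=\nu(R)$, where $R$ is the square of
side $\ell$ containing it. Put $\bar\nu=0$ where $X\notin A_{1/2}$. On a square
$R$ of side $\ell$, the sets $\{X\in A_\ell\}$ and $\{\bar\nu>\nu(R)\}$ agree
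almost everywhere. Furthermore,
\begin{equation}\label{rows}
\{\nu(R)<\bar\nu\le\nu(R)+\lambda\}\text{ has density $O(\lambda)$ in each row and
column of }R.
\end{equation}
Indeed, the points that receive their value from $R'$ have density $O(\mu(R'))$ in
each row and column of $R'$. Over any point, the relevant $\mu(R')$ add up to at
most $\lambda$.

For $\lambda\in2^{\mathbb Z}$ and $i\ge0$, let
$F^{\lambda,i}=F1_{\{\lfloor\bar\nu/\lambda\rfloor=2i+1\}}$. Let $\cB_{\lambda,i}$
consist of the cells whose box $R$ has $\lfloor\nu(R)/\lambda\rfloor=2i$.
Comparing binary expansions, we see that on its box $F_Q$ is the sum of the
$F^{\lambda,i}$ with $Q\in\cB_{\lambda,i}$. Fix a system of size at most $d$ and
new subspaces. Then $[TP_W]\le\sum_\lambda\Sigma_\lambda^{1/2}$, where
\[
\Sigma_\lambda=\sum_i\sum_{Q\in\cB_{\lambda,i}}
\ell_Q^2\|T_{F^{\lambda,i}}P_W\|_{\mathcal S_2}^2
\le|Q_1\cap\{\bar\nu\ge\lambda\}|\lesssim\min(1,\lambda^{-1})
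\]
by \eqref{orth}.

For a second bound, partition the union of the boxes of $\cB_{\lambda,i}$ into the
maximal squares $L$ that lie in such a box and contain none. Let $d_L$ count the
$u$ with $L\subset Q_u$ and $\ell_{Q_u}$ greater than the side of $L$. Among the
cells whose box contains $L$, at most one has $N_v$ nonconstant on $L$. So on $L$
all their spaces $W_Q$ lie in one space of dimension at most $2d_L$. By
\eqref{orth} and H\"older's inequality for Schatten norms,
\[
\Sigma_\lambda\lesssim\sum_i\sum_L|L|\,d_L^{1/2}\,
\|T_{F^{\lambda,i}}\|_{\mathcal S_4(L)}^2 .
\]
The parent $R$ of $L$ lies between two boxes of $\cB_{\lambda,i}$, so
$\lfloor\nu(R)/\lambda\rfloor=2i$. Thus \eqref{S4} applies to the last factor. By
\eqref{rows} and Schur's test, that factor is also at most
$\|T\|\|T\|_{\mathcal S_2}\lesssim\lambda^{3/2}$.

A point lies in a square $L$ for at most $1+\nu^*/\lambda$ values of $i$, whence
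$\sum_{i,L}|L|d_L^{1/2}\lesssim(1+\lambda^{-1})d^{1/2}$. The $F^{\lambda,i}$ have
disjoint supports for fixed $\lambda$. Using $d_L^{1/2}\le d^{1/2}+d^{-1/2}d_L$,
and \eqref{mass} on $Q_1$ and on each $Q_u$, we get
\[
\sum_{i,L}d_L^{1/2}\int_L|F^{\lambda,i}|\lesssim
d^{1/2}(\alpha\xi\upsilon+\rho).
\]
Altogether $\Sigma_\lambda\lesssim\min(1,\lambda^{-1})$ and
\[
\Sigma_\lambda\lesssim d^{1/2}\min\bigl(\alpha^2\xi\upsilon
+\rho^{1/2}(1+\lambda^{-1}),\ \lambda^{1/2},\ \lambda^{-1}\bigr).
\]
Summing the square roots of the second bound gives $\kappa d^{1/4}$. Using the
geometric mean of the two bounds instead gives $O(d^{1/8})$.
\end{proof}

The following lemma passes from regular inputs to arbitrary ones.

\begin{lem}\label{removal}
Fix the other two inputs, a set $Y\subset y(Q_0)$, and $\lambda,\eta\in[0,1]$.
Suppose that
\[
|Q_1|^{-1}\Phi_{\cB'}\lessapprox_{\rho+\eta}\lambda\alpha\xi\upsilon
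\]
whenever $\cB'\subset\cB$ is rooted with top $Q_1$, the first input is
$(\alpha,\rho)$-regular with support $S\times S'$, and $S$, $S'\cap Y$ have
densities at most $\xi,\upsilon$ on $\cB'$. Then
$\Phi_\cB\lessapprox_\eta\lambda|A||Y|$ whenever $|F_1|\le1_A(X)$ and
$A\subset X(Q_0)$.
\end{lem}

\begin{proof}
First let $S,S'$ lie in intervals of length $\ell$. Consider an input that has the
regular form at all scales up to $\ell$ and vanishes on larger cells. Sort the
cells meeting $S\times S'$ by the densities $\xi,\upsilon$ of $S$ and $S'\cap Y$,
rounded up to powers of two that are at least $\rho+\eta$. The maximal cells of a
class have total area $O(\ell^2)$. Unless $\xi$ or $\upsilon$ is the smallest
permitted value, the Hardy--Littlewood inequality in $x$ and in $y$ improves this
to $C\min(\ell,|S|/\xi)\min(\ell,|S'\cap Y|/\upsilon)$. Summing the hypothesis
gives $\ell^{-2}\Phi_\cB\lessapprox_{\rho+\eta}\ell^{-2}\lambda\alpha|S||S'\cap Y|$.
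Thus for $\delta\le1/2$ there is $c(\delta)\in(0,1]$ such that, for all
$\theta\in(0,1)$,
\begin{equation}\label{rect}
\Phi_\cB\lesssim_\delta\theta^{-2\delta}\lambda\alpha|S||S'\cap Y|
+\ell^2\bigl(\theta+\rho^{c(\delta)}+\eta^{c(\delta)}\bigr).
\end{equation}

Fix an integer $n>3$ and $0<\tau\le1/2$. Put $\rho_{-1}=\tau$, and for
$i=0,\dots,n$ define successively
\[
\alpha_i=\tau^{1-i/n},\quad\theta_i=\rho_{i-1}^4,\quad
\theta_i^{2\delta_i}=\tau^{1/n},\quad\rho_i=\theta_i^{1/c(\delta_i)}.
\]
The $\delta_i$, and the exponents of $\tau$ in $\theta_i,\rho_i$, depend only on
$n$ and $i$.

We split $A$ into pieces. Each piece $A'$ will have a generation, a scale $\ell$,
sets $S,S'$ in intervals of length $\ell$, and a number $\gamma$, such that
$\Gamma>\gamma$ on $A'$, where
\[
\Gamma(2x-y)=\ell^{-1}\int1_S(x+t)1_{S'}(y+2t)\,dt .
\]
Generation $0$ consists of $A$, with $\ell=8$, suitable intervals $S,S'$, and
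$\gamma=1/4$. Given a piece of generation $i$, run through the dyadic scales
$\ell$ from its own down to the smallest scale of $\cB$. Suppose that its remaining
part $A''$ violates \eqref{spread} with $\alpha_i,\rho_i$ for some $S,S'$. Then
\[
\int_{A''}\Gamma>\alpha_i|S||S'|/\ell+\rho_i\ell .
\]
Here $\Gamma\le1$ is supported in an interval of length $3\ell$. Hence there is a
dyadic $\gamma$ with $\rho_i\lesssim\gamma\le1$ for which
$A'=A''\cap\{\Gamma>\gamma\}$ satisfies
\[
\gamma|A'|\log(2/\rho_i)\gtrsim\alpha_i|S||S'|/\ell+\rho_i\ell .
\]
Remove $A'$, declare it a piece of generation $i+1$ and scale $\ell$, and repeat
until the remainder is spread at this scale. There are finitely many removals, and
none from generation $n$. The pieces of one generation are disjoint. For generation
$i\ge1$ this gives
\begin{equation}\label{cost}
\sum\frac{\alpha_i|S||S'|}{\gamma\ell}\lesssim\tau^{-2/n}|A|,\qquad
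\sum\frac\ell\gamma\lesssim\rho_{i-1}^{-3}.
\end{equation}
For $i=0$ the two sums are $O(\tau)$ and $O(1)$.

At any scale $\ell'$, the set $A$ is the disjoint union of the remainders
$A'_{\ell'}$ of the pieces of scale at least $\ell'$. For a piece of scale $\ell$,
\[
F_11_{A'_{\ell'}}(X)=\frac1{\gamma\ell}\int
\Bigl(F_1\frac{\gamma1_{A'}}\Gamma(X)\,1_S(x+t)1_{S'}(y+2t)\Bigr)
1_{A'_{\ell'}}(X)\,dt .
\]
Estimate \eqref{rect} applies to each integrand. Only $t$ in an interval of length
$O(1)$ contribute, and $\int|(S'-2t)\cap Y|\,dt\le|S'||Y|$. Summing with
\eqref{cost}, we find
\[
\Phi_\cB\lesssim_n\tau^{-3/n}(\lambda|A||Y|+\tau)+\tau^{-C}\eta^c,
\]
with $C,c$ depending on $n$. Take
$\tau=\min(\frac12,\lambda|A||Y|+\eta^{c/(2C)})$ and $n$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Suppose first that, on a rooted family, the first two inputs are $(\alpha,\rho)$-
and $(\beta,\rho')$-regular, with supports $S_x\times S_y$ and $S_y'\times S_z$. Let
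$S_x$, $S_y\cap S'_y$, $S_z$ have densities at most $\xi,\upsilon,\zeta$. We may
restrict $y$ to $S_y\cap S_y'$, and $F_3$ to $S_z\times S_x$. Then $F_3$ has
profile $C\xi\zeta$. By Lemma~\ref{regular} and \eqref{three},
\[
|Q_1|^{-1}\Phi\lesssim(\xi\zeta)^{1/2}\sum_{k\ge0}(k+1)
\min(\kappa_1\kappa_2,2^{-k/4})
\lessapprox_{\rho+\rho'}\alpha\beta\xi\upsilon\zeta .
\]
Next let only the first input be regular on a rooted family, with $S_x,S_y$ of
densities at most $\xi,\upsilon$. Rescale its top $Q_1$ to unit area. Apply
Lemma~\ref{removal} to $F_2$, with $Y=S_y\cap y(Q_1)$, $\lambda=\alpha\xi$ and
$\eta=\rho$. This gives $|Q_1|^{-1}\Phi\lessapprox_\rho b\alpha\xi\upsilon$.
Finally apply Lemma~\ref{removal} to $F_1$, with $Y=y(Q_0)$, $\lambda=b$ and
$\eta=0$.
\end{proof}

\section{Variational estimates for the dyadic model}

We now show that a martingale seminorm of the model is controlled by its sums with
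arbitrary signs and by its square function. Let $m=1$ and $N_v=\h_{I_v}$, and put
\[
Z(\varepsilon)=\sum_{Q\in\cB,\ \ell_Q>\varepsilon}B_Q,\qquad
S_1=\Bigl(\sum_{Q\in\cB}K_Q^2\Bigr)^{1/2}.
\]
Conditions (a) and (b) survive a dilation of $\varepsilon$, so we may still take
$|Q_0|=1$.

\begin{prop}\label{lift}
Let $\cN$ be a martingale seminorm, $|F_1|,|F_2|\le1$, $E\subset Q_0$ and
$1<p_0<\infty$. Then $\int_E\cN(Z)\lesssim\Theta\log(2+1/\Theta)$, where
\[
\Theta=\sup_\pm\int_E\Bigl|\sum_{Q\in\cB}\pm B_Q\Bigr|
+|E|^{1-1/p_0}\|S_1\|_{p_0}.
\]
\end{prop}

Regard $Q_0$ as a probability space. Let $\cD_j$ be generated by the dyadic squares
of side $2^{-j}$ in $(x,z)$, and choose $J$ with $2^{-J}<\min\ell_Q$. Put
$\h_j=\sum_{|I|=2^{-j}}\h_I$. To a sequence $c=(c_j)$ of functions associate
$S(c)=(\sum c_j^2)^{1/2}$ and the process
\[
Y_j(c)=\sum_{i<j}c_i\,\h_i(x)\h_i(z),\qquad0\le j\le J.
\]
Let $K_j=\sum_{\ell_Q=2^{-j}}K_Q$, and define the sequence $K^{(k)}$ likewise. Then
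$Z$ is the step path of $Y(K)$.

Consider $(\cD_j)$-stopping times $0=\tau_0\le\tau_1\le\cdots$ that increase
strictly until they reach $J$, after $\mathsf n$ steps. Put $n=\E\mathsf n$. For a
process $Y$, which need not be adapted, define
\[
\var_\tau Y=\E\sum_i\E\bigl(|Y_{\tau_{i+1}}-Y_{\tau_i}|^2\bigm|
\cD_{\tau_{i+1}}\bigr)^{1/2}.
\]
If $M$ is a martingale for a filtration containing $(\cD_j)$, orthogonality and the
Cauchy--Schwarz inequality give
\begin{equation}\label{varM}
\var_\tau M\le n^{1/2}\|M_J\|_2 .
\end{equation}

\begin{lem}\label{enlarge}
For each $k\ge0$ there is a linear map $c\mapsto M^k(c)$ with the following
properties. The process $M^k(c)$ is a sum of three martingales, for filtrations
containing $(\cD_j)$. Each has $L^{p_0}$ norm at most $C_{p_0}\|S(c)\|_{p_0}$ for
$1<p_0<\infty$. If $c=K-K^{(k')}$ with $0\le k'\le k$, then
\[
\var_\tau\bigl(Y(c)-M^k(c)\bigr)\lesssim2^{Ck}\quad\text{for all }\tau .
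\]
\end{lem}

\begin{proof}
Take the systems of Lemma~\ref{select} for $F_1,F_2$ at levels at most $k$. On a
square of $\cD_j$, the \emph{type} of $x$ is the list of values $u(x)$ for which
$Q_u$ strictly contains the square. Let $\E_j^x$ be the conditional expectation
given $\cD_j$, $z$ and the type of $x$. Define $\E_j^z$ symmetrically. On each
square these act in different variables, so they commute. Each of $\E_j^x$,
$\E_j^z$, $\E_j^x\E_j^z$ comes from an increasing filtration. Put
$\theta_j^x=\E_j^x\h_j(x)$ and $\theta_j^z=\E_j^z\h_j(z)$.

Consider the Shannon entropy of the type of $x$ on a square. Passing to the four
children lowers its mean by the mutual information of the type and $\h_j(x)$. By
Pinsker's inequality, this is at least half the mean of $(\theta_j^x)^2$. Adding a
function $u$ to the list raises the entropy by $O(k+1)$, because $u$ takes
$O(2^{k/2})$ values. The entropy starts at zero and stays nonnegative. The same
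holds for $z$, and so
\begin{equation}\label{entropy}
\E\sum_j(\theta_j^x)^2+(\theta_j^z)^2\lesssim(k+1)2^k .
\end{equation}

Omitting the index $j$, let the three martingales have the increments
\begin{gather*}
(\E^x\E^zc)\,\bigl(\h(x)\h(z)-\theta^x\theta^z\bigr),\\
\bigl((1-\E^x)\E^zc\bigr)\,\h(x)\bigl(\h(z)-\theta^z\bigr),\qquad
\bigl(\E^x(1-\E^z)c\bigr)\,\bigl(\h(x)-\theta^x\bigr)\h(z).
\end{gather*}
These are martingale differences for $\E^x\E^z$, $\E^z$ and $\E^x$ respectively.
The norm bounds follow from the inequalities of Burkholder \cite{Bu} and Stein
\cite{St}.

For $c=K-K^{(k')}$, Lemma~\ref{structure} gives $c=K'+K''$ with $\E^zK'=K'$ and
$\E^xK''=K''$. Hence $(1-\E^x)(1-\E^z)c=0$, and the increment of $Y(c)-M^k(c)$ is
\[
(\E^x\E^zc)\theta^x\theta^z+\bigl((1-\E^x)K'\bigr)\h(x)\theta^z
+\bigl((1-\E^z)K''\bigr)\theta^x\h(z).
\]
Its modulus is at most $(w'+2\E^xw')|\theta^z|+|\theta^x|(w''+2\E^zw'')$. Each of
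these two terms is a product $a_jb_j$ in which, on every square of $\cD_j$, $a_j$
depends only on $x$ and $b_j$ only on $z$. On an atom of $\cD_{\tau_{i+1}}$ the
variables $x,z$ are independent. With sums over $\tau_i\le j<\tau_{i+1}$, the mean
of $(\sum a_jb_j)^2$ on that atom is therefore at most the product of the means of
$\sum a_j^2$ and $\sum b_j^2$. So the term contributes at most
$\E\sum_j(a_j^2+b_j^2)$ to $\var_\tau$. Apply \eqref{entropy} and
Lemma~\ref{structure}.
\end{proof}

\begin{lem}\label{rest}
For $k\ge0$ we have $\var_\tau Y(K^{(k)})\lesssim k+1+2^{-k/3}n^{1/2}$.
\end{lem}

\begin{proof}
Write $Y=Y(K^{(k)})$. There are functions $G_i$ with
$\E(G_i^2|\cD_{\tau_{i+1}})\le1_{\{\tau_i<J\}}$ such that
$\var_\tau Y=\sum_i\E(Y_{\tau_{i+1}}-Y_{\tau_i})G_i$. If $\ell_Q=2^{-j}$, the index
$i$ with $\tau_i\le j<\tau_{i+1}$ is constant on $I_x\times I_z$. Use $G_i$ as the
third input at $Q$. Then $\|T_3\|\le1$, and \eqref{orth}, applied to each $G_i$,
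shows that this input has the constant profile $n$. Also
\[
\var_\tau Y=\sum_Q\ell_Q^2\tr(N_xT_1^{(k)}N_yT_2^{(k)}N_zT_3).
\]
Now apply Lemma~\ref{trace}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lift}]
Fix $k_0\ge1$ and write $Y(K)=M+M'+R$, where
\[
M=M^{k_0}(K),\qquad
M'=-M^{k_0}(K^{(k_0)})+\sum_{k>k_0}M^k(K^{(k-1)}-K^{(k)}).
\]
By Lemmas~\ref{structure} and~\ref{enlarge}, $M'$ is a sum of martingales whose
$L^2$ norms add up to $O(2^{-k_0/3})$. Property (b) gives
\begin{equation}\label{mart}
\int_E\cN(M+M')\lesssim\Theta+2^{-k_0/3}.
\end{equation}
By (a), it remains to bound $V_2(R)$. For every $k\ge k_0$,
\begin{multline*}
R=(Y-M^{k_0})(K-K^{(k_0)})+\sum_{k_0<i\le k}(Y-M^i)(K^{(i-1)}-K^{(i)})\\
+Y(K^{(k)})-\sum_{i>k}M^i(K^{(i-1)}-K^{(i)}).
\end{multline*}
Lemmas~\ref{enlarge} and~\ref{rest} and \eqref{varM} yield, for all $\tau$,
\begin{equation}\label{varR}
\var_\tau R\lesssim2^{C_1k}+2^{-k/3}n^{1/2}.
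\end{equation}

Put $\eta_k=2^{-(C_1+1)k}$. Let $\tau^k_0=0$, and let $\tau^k_{i+1}$ be the first
$j>\tau^k_i$ with $\E(|R_j-R_{\tau_i^k}|^2|\cD_j)>\eta_k^2$, or $J$ if there is
none. Let $n_k$ be the mean number of steps. The left side of \eqref{varR} is then
at least $\eta_k(n_k-1)$, and so
\[
\eta_k^2n_k\lesssim2^{-2k/3}.
\]
Let $R^k_j$ be the value of $R$ at the last of the times $\tau_i^k\le j$. Then
$\E(|R_j-R_j^k|^2|\cD_j)\le\eta_k^2$ for all $j$. The path $R^{k+1}-R^k$ starts at
zero and changes only at the times $\tau^k_i$ and $\tau^{k+1}_i$. Its squared
$2$-variation is at most four times the sum of its squares at these times.
Therefore
\[
\E\,V_2(R^{k+1}-R^k)^2\lesssim\eta_k^2(n_k+n_{k+1})\lesssim2^{-2k/3},
\]
and summing in $k$ gives $\|V_2(R-R^{k_0})\|_2\lesssim2^{-k_0/3}$.

Finally let $\tau=\tau^{k_0}$. The Rademacher--Menshov inequality reads
\[
V_2(R^{k_0})\lesssim\sum_{l\ge0}1_{\{\mathsf n\ge2^l\}}\Delta_l(R),\qquad
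\Delta_l(R)^2=\sum_i|R_{\tau_{(i+1)2^l}}-R_{\tau_{i2^l}}|^2 .
\]
Insert $R=Y(K)-M-M'$. A choice of signs for the terms of $\Delta_l(Y(K))$ amounts
to a choice of signs for the $B_Q$. So the inequalities of Khintchine and
Burkholder give $\int_E\Delta_l(R)\lesssim\Theta+2^{-k_0/3}$. Together with
Proposition~\ref{L2}, they also give $\int_{E'}\Delta_l(R)\lesssim|E'|^{1/2}$ for
every set $E'$. We use the second bound with $E'=\{\mathsf n\ge2^l\}$ when
$2^l>2^{k_0}n_{k_0}$, and the first for the remaining $O(k_0)$ values of $l$. With
\eqref{mart} this proves
\[
\int_E\cN(Z)\lesssim k_0(\Theta+2^{-k_0/3}).
\]
Choose $k_0=\lceil3\log_2(2+1/\Theta)\rceil$.
\end{proof}

\section{Variational estimates for the smooth truncation and the error term}

In this section we return to the sharp truncations and prove
Theorems~\ref{general} and~\ref{tri}. The integrals defining the truncations
converge absolutely almost everywhere. By Fatou's lemma we may assume that $f,g$,
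or $F,G$, are bounded with compact support.

Let $\phi(t)=\iint\h(a)\h(b)\h(t+a+b)\,da\,db$, where $\h=\h_{[0,1)}$. This is a
$C^1$ function supported in $[-2,1]$, and direct integration gives $\int\phi=0$ and
$\int_0^1\phi=-1/24$. Thus $\chi_0(u)=-24\int_0^u\phi$ equals $1$ for $|u|\ge2$.
Let $\varphi$ be as in \eqref{phi}. The mean of $\sum_{\ell_Q=\ell}B_Q$ over
translations of the grid is $\frac14\int\varphi(t)\phi(t/\ell)\,dt/\ell$, and
\[
\int_\varepsilon^\infty\phi(t/\ell)\frac{d\ell}{\ell^2}
=-\frac{\chi_0(t/\varepsilon)}{24\,t}.
\]
Form $Z$ with all cells such that $\ell_Q=\lambda2^j$, $|j|\le n$. Average over
translations, and over $\lambda\in[1,2)$ with respect to $d\lambda/\lambda$. As
$n\to\infty$, the result converges for each $\varepsilon$ to a fixed nonzero
multiple of
\begin{equation}\label{smooth}
\int\varphi(t)\chi_0(t/\varepsilon)\frac{dt}t .
\end{equation}
Reflected grids give $\chi_0(-u)$ in place of $\chi_0(u)$. Our smooth truncation
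uses the even part $\chi$ of $\chi_0$. The error term is
\[
E_\varepsilon=\int\varphi(t)D(t/\varepsilon)\frac{dt}\varepsilon,\qquad
D(u)=\frac{1_{\{|u|>1\}}-\chi(u)}u .
\]
The kernel $D$ has mean zero, bounded variation, and support in $[-2,2]$.

To control the error term, define for dyadic $\ell$, and for any family $\cB$ and
$m\ge1$,
\begin{gather*}
v_\ell=\inf_{c\in\R}\ell^{-1}V_2\Bigl(\int_0^u(\varphi-c):|u|\le4\ell\Bigr),\\
S_m^2=\sum_{Q\in\cB}1_{I_x\times I_z}\sum_{I\subset I_y,\ |I|=2^{1-m}\ell_Q}
\Bigl|\frac1{\ell_Q}\int F_1(x,y)F_2(y,z)\h_I(y)\,dy\Bigr|^2 .
\end{gather*}
This agrees with the earlier definition of $S_1$, and $|K_Q|\lesssim v_{\ell_Q}$.

\begin{lem}\label{error}
At every point, $V_2(E_\varepsilon:\varepsilon>0)\lesssim(\sum_\ell v_\ell^2)^{1/2}$.
For a finite set $\mathfrak L$ of dyadic lengths,
$(\sum_{\ell\in\mathfrak L}v_\ell^2)^{1/2}$ is at most a constant times the mean of
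$\sum_mS_m$ over translations of the grid. Here $S_m$ is formed with the cells that
contain the point and have $\ell_Q\in16\mathfrak L$.
\end{lem}

\begin{proof}
With $G(u)=\int_0^u(\varphi-c)$, integration by parts gives
$E_\varepsilon=-\varepsilon^{-1}\int G(\varepsilon u)\,dD(u)$. So the supremum and
the $2$-variation of $E_\varepsilon$ on $[\ell,2\ell]$ are $O(v_\ell)$. This proves
the first claim.

With probability bounded below, there is a cell with $\ell_Q=16\ell$ such that
$(x,z)\in I_x\times I_z$ and $x+z+[-4\ell,4\ell]\subset I_y$. Expand
$F_1(x,\cdot)F_2(\cdot,z)$ in Haar functions on $I_y$. The primitive of one
generation is a sum of disjoint tents, whose $2$-variation is at most a constant
times the $\ell^2$ norm of their heights. This bounds $v_\ell$, and Minkowski's
inequality gives the second claim.
\end{proof}

Put $\mathcal V_\cB=\cN(Z)+\sum_mS_m$. This is subadditive in $\cB$. Let $J_Q$ be
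the interval concentric with $X(Q)$ and $40$ times as long.

\begin{lem}\label{local}
Let $\delta\in(0,1)$ and $a,b\le1$.
\begin{enumerate}[\rm(i)]
\item If $|F_1|,|F_2|\le1$ satisfy the hypothesis of Proposition~\ref{L2}, then
$\int_E\mathcal V_\cB\lesssim(ab|E|)^{(1-\delta)/2}$ for $E\subset Q_0$.
\item Let $F_1=f(X)$ and $F_2=g(X)$, with $|f|\le1_A$ and $|g|\le1_B$. Suppose that
$\av{1_A}_{J_Q}\le a$ and $\av{1_B}_{J_Q}\le b$ for $Q\in\cB$. Then, for
$E\subset X(Q_0)$,
\[
\int\mathcal V_\cB1_E(X)\lesssim\mathfrak m^{1-\delta},\qquad
\mathfrak m=\min(ab,a|E|,b|E|).
\]
\end{enumerate}
\end{lem}

\begin{proof}
We prove (ii). Split $\cB$ into $m$ families whose sides have ratios in
$2^{m\mathbb Z}$, and use the multipliers \eqref{signs}. Proposition~\ref{small},
applied to each pair of inputs, gives
\begin{equation}\label{uncond}
\int\Bigl|\sum\pm B_Q\Bigr|1_E(X)\lesssim\mathfrak m^{1-\delta}
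\end{equation}
for each family. For the pair $F_1,F_2$ we apply it on each maximal cell. For the
other pairs, $E$ plays the role of $A$. By Khintchine's inequality,
$\int S_m1_E(X)\lesssim m\,\mathfrak m^{1-\delta}$. Lemma~\ref{structure} gives
$\|S_m\|_2^2\lesssim m(2^{Ck-m}+2^{-2k/3})$ for every $k$, so
$\|S_m\|_2\lesssim2^{-cm}$. Since $\delta$ is arbitrary,
\begin{equation}\label{Sm}
\int\sum_mS_m\,1_E(X)\lesssim\mathfrak m^{1-\delta}.
\end{equation}
So far we have used the densities of $A,B$ only on the intervals $X(Q)$.

By Proposition~\ref{lift} and \eqref{uncond}, it remains to find
$p_0=p_0(\delta)$ with $|E|^{1-1/p_0}\|S_1\|_{p_0}\lesssim\mathfrak m^{1-2\delta}$,
for small $\delta$. If $\mathfrak m=ab$, take $p_0$ close to $1$, and interpolate
between $\|S_1\|_1\lesssim(ab)^{1-\delta}$ and $\|S_1\|_2\lesssim1$.

Otherwise, note that $v_\ell$ is a function of $X$. We have $S_1\lesssim\sigma(X)$,
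where $\sigma(u)^2$ is the sum of $v_\ell(u)^2$ over the lengths $\ell=\ell_Q$ with
$Q\in\cB$ and $u\in X(Q)$. Apply Lemma~\ref{error} to $\sigma(X)$ at the points with
$X\in X(Q_0)$ and $x\in x(Q_0)$. Each cell $Q'$ that appears satisfies
$X(Q')\subset J_Q$ and $\ell_{Q'}=16\ell_Q$ for some $Q\in\cB$. In each grid these
cells lie in boundedly many cells of side $16$. So \eqref{Sm} gives
\[
\int_{E'}\sigma\lesssim\bigl(|E'|\min(a,b)\bigr)^{1-\delta}
\quad\text{for all }E'\subset X(Q_0).
\]
Hence $\|S_1\|_{p_0}\lesssim\min(a,b)^{1-\delta}$ for $p_0=1/(2\delta)$, as
required.

Part (i) is proved in the same way, with Proposition~\ref{L2} in place of
Proposition~\ref{small} and with $p_0=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Fix a grid and a finite range of scales, and let $\cB$ consist of all cells of
these scales inside one of the largest, $Q_0$. Let
$\lambda_1(Q),\lambda_2(Q),\lambda_3(Q)$ be the averages $\av f_{r_1,J_Q}$,
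$\av g_{r_2,J_Q}$, $\av h_{r_3,J_Q}$. Declare $Q_0$ a stopping cell. The next
stopping cells inside a stopping cell $Q$ are the maximal $Q'$ with
$\lambda_i(Q')>C\lambda_i(Q)$ for some $i$. For large $C$ they cover at most half
of $Q$, by the Hardy--Littlewood inequality. Let $\cB(Q)$ be the set of cells whose
smallest stopping ancestor is $Q$.

Split $f$ into the part where $|f|\le\lambda_1(Q)$ and the parts where
$|f|\approx2^j\lambda_1(Q)$, $j\ge1$. The support of the $j$th part has density
$O(2^{-jr_1})$ on $J_{Q'}$ for all $Q'\in\cB(Q)$. Split $g$ and $h$ likewise. Choose
$\theta_i\in(1/r_i,1]$ with $\sum\theta_i=2$, and note that
$\mathfrak m\le a^{\theta_1}b^{\theta_2}|E|^{\theta_3}$. For small $\delta$ the
bounds of Lemma~\ref{local}(ii) are therefore summable over the parts, and
\[
\int\mathcal V_{\cB(Q)}|h(X)|\lesssim|Q|\lambda_1(Q)\lambda_2(Q)\lambda_3(Q).
\]
Let $\mathcal M$ be the integrand on the right of \eqref{sparse}. Summing over the
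stopping cells gives $\int\mathcal V_\cB|h(X)|\lesssim\int_{Q_0}\mathcal M(X)$.

Sum over the cells $Q_0$ meeting the strip $|x|\le L$, and average over the grids.
Divide by $L$, let $L\to\infty$, and then let the range of scales increase. The
inequalities of Minkowski and Fatou give \eqref{sparse} for the path
\eqref{smooth}, and so for the smooth truncation. Lemma~\ref{error} and (a) give it
for the error term. This proves \eqref{sparse}.

If $p>1$, choose admissible $r_1<r$, $r_2<s$, $r_3<p'$, and use duality and the
maximal theorem. If $p\le1$, choose $1<r_1<r$, $1<r_2<s$ and $r_3$ large. Put
$w(x)=\sup_{J\ni x}\av f_{r_1,J}\av g_{r_2,J}$ and $h=w^{p-1}$. Then
$\mathcal M\le w^p$, so $\cN=\cN(H_\varepsilon(f,g):\varepsilon>0)$ satisfies
\[
\int\cN^p\le\Bigl(\int\cN w^{p-1}\Bigr)^p\Bigl(\int w^p\Bigr)^{1-p}
\lesssim\int w^p\lesssim\|f\|_r^p\|g\|_s^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tri}]
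Repeat the argument with averages over $Q$, exponents $r_i>2$, and
Lemma~\ref{local}(i). This gives \eqref{sparse} for $\mathcal T_\varepsilon$, with
squares in place of intervals, and hence the first claim. For the second, take the
three functions to be $f,g,h$ of $\beta x+\alpha z$. The mean of a nonnegative
function of this form over a square is at most twice its mean over the image
interval. Averaging along long strips as above gives \eqref{sparse} for $r_i>2$,
uniformly in $\alpha,\beta$.
\end{proof}

\begin{rem}
Theorem~\ref{general} also holds for the averages
$\varepsilon^{-1}\int_0^\varepsilon f(x-t)g(x+t)\,dt$. Indeed, by \eqref{smooth} it
holds for the dilates of the compactly supported kernel $(\chi_0(u)-\chi_0(-u))/u$.
This kernel has integral $48\int\phi(u)\log|u|\,du=240\log2-162\log3\ne0$.
Subtracting a multiple of it from $1_{[0,1]}$ leaves a kernel with the three
properties of $D$ used in Lemma~\ref{error}.
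\end{rem}

\section{Brownian motion and sharpness}

It remains to decide which symmetric norms are admissible.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $V_\Psi(W)<\infty$ almost surely. By Fernique's theorem, all its moments are
finite. If $\sum a_i^2=1$, partition $[0,1]$ into intervals of lengths $a_i^2$.
Jensen's inequality then gives $\Psi(a)\lesssim\E V_\Psi(W)$, which proves (a).

For (b) we use a Skorokhod embedding, as L\'epingle did. Realize the martingale as
$W_{T_1},\dots,W_{T_n}$, where $W$ now runs for all times and is uniformly
integrable up to $T=T_n$ \cite{Mo}. Its variation is at most
\[
\sum_{j\in\mathbb Z}1_{\{T>4^j\}}V_\Psi(W_t:4^j\le t\le4^{j+1}).
\]
The last factor is independent of the past at time $4^j$, and has the law of
$\sqrt3\,2^jV_\Psi(W_t:t\le1)$. By Rosenthal's inequality for nonnegative adapted
sequences \cite{Bu}, the $L^{p_0}$ norm of the sum is $O(\|T^{1/2}\|_{p_0})$. This
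is $O(\|M_n\|_{p_0})$ by the Burkholder--Davis--Gundy and Doob inequalities. So
Theorem~\ref{general} applies.

Conversely, assume \eqref{VPsi} with constant $C_\Psi$. By symmetry we may assume
$r<\infty$. Let $g$ be a test function equal to $1$ on $[-1,8]$. For a large integer
$L$ put
\[
f(x)=g(x)\,n^{-1/2}\sum_{j=1}^n\cos(L^jx),\qquad\varepsilon_j=L^{-j-1/2}.
\]
By lacunarity $\|f\|_r\lesssim1$. As $L\to\infty$, uniformly on $[0,2\pi]$,
\[
H_{\varepsilon_j}(f,g)(x)-H_{\varepsilon_{j-1}}(f,g)(x)
=\pi n^{-1/2}\sin(L^jx)+o(1),\qquad1\le j\le n,
\]
and the angles $L^jx$ become independent and uniform. Now let $n\to\infty$. Apply
the central limit theorem at finitely many times, and then monotone convergence. We
obtain
\begin{equation}\label{lower}
\|V_\Psi(W)\|_{L^p}\lesssim_{r,s}C_\Psi,
\end{equation}
and in particular $V_\Psi(W)<\infty$ almost surely.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
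(i) Since $\psi(t)/t$ increases, the Luxemburg functional of $\psi$ is equivalent to
a symmetric norm. Taylor's theorem \cite{Ta} states that, almost surely,
$\sum\psi(|W_{t_{i+1}}-W_{t_i}|)$ is bounded over all partitions of $[0,1]$. Apply
Theorem~\ref{main}.

(ii) By monotonicity in $q$ and \eqref{lower}, only $q$ near $2$ matters. We have
$t^q\lesssim\log(e+\frac1{q-2})\psi(t)$ for $t\le2$, so (i) gives the upper bound.

For the lower bound let $n=\lfloor1/(q-2)\rfloor$. The variables
$\gamma_I=|I|^{-1/2}\int\h_I\,dW$, with $I\subset[0,1)$ dyadic, are independent
standard Gaussians. Select the maximal $I$ with $|I|\ge2^{-n}$ and
$\gamma_I^2\ge\log n$. For large $n$, a given point is uncovered with probability at
most $(1-n^{-2/3})^n$. Hence $\sum|I|\ge1/2$ with probability at least $1/2$. On one
half of each selected $I$, the increment of $W$ has modulus at least
$\frac12(|I|\log n)^{1/2}$. Also $|I|^{q/2}\ge|I|/2$. So
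$V_q(W)\gtrsim(\log n)^{1/2}$ on this event, and \eqref{lower} applies.

(iii) The waiting times between successive displacements of $W$ by $\lambda/2$ are
independent, with mean $\lambda^2/4$ and variance $O(\lambda^4)$. By Chebyshev's
inequality and the Borel--Cantelli lemma along $\lambda=2^{-j}$, there are almost
surely $O(\lambda^{-2})$ such displacements before time $1$. An interval on which
the increment exceeds $\lambda$ in modulus contains the end of one of them. Thus
$V_{\ell^{2,\infty}}(W)<\infty$.

(iv) The oscillation seminorm is at most $V_2$. It satisfies (b), uniformly in
$(t_i)$, by the martingale oscillation inequality \cite{JKRW}. Apply
Theorem~\ref{general}.
\end{proof}

\end{document}
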